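\documentclass{amsart}
\usepackage{amsmath,amsfonts,amssymb}
\usepackage{tikz}
\usepackage{url}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\calE}{{\mathcal E}}
\newcommand{\calL}{{\mathcal L}}
\newcommand{\calC}{{\mathcal C}}
\newcommand{\calB}{{\mathcal B}}
\newcommand{\up}{{\bf e}_2}
\newcommand{\eps}{\varepsilon}

\title[A first-order transition for soft discs]{A first-order transition to local crystalline order for soft discs in two dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a first-order phase transition for identical particles in the plane which interact only with their nearest neighbours, through a rotation invariant pair potential. The potentials are soft relatives of the Heitmann-Radin potential: they have a hard core, a well with a unique minimum and a nearly flat bottom, and a range of less than $\sqrt2$ core diameters. At every sufficiently low positive temperature there is a chemical potential at which the density jumps from almost zero to almost that of the triangular lattice. At fixed intermediate density and fixed low temperature, all but a small fraction of $N\to\infty$ particles gather in a locally crystalline body of perimeter $O(\sqrt N)$. No long-range force, many-body term or reference lattice is present. The proof combines (i) a local, nonnegative form of the Gauss-Bonnet energy decomposition of De Luca and Friesecke, (ii) almost completely triangulated grain boundaries between arbitrary crystals, and (iii) an entropy inequality which bounds partition functions in domains of any shape and takes the place of a cluster expansion for the solid.
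\end{abstract}

\maketitle

\section{Introduction}
A cold vapour which is slowly compressed does not become dense gradually. At a sharply defined pressure it deposits a solid, and the two forms of matter then exist side by side. Deriving this behaviour from the forces between atoms is part of the {\it crystallization problem} \cite{BL}. Most rigorous work on that problem concerns zero temperature, where it becomes a question about energy minimizers.

The purpose of this paper is to establish the sharp transition at {\it positive} temperature, for a class of the short-range models in two dimensions on which the zero-temperature theory was built. We follow up a suggestion of De Luca and Friesecke \cite{DF}, who proposed that their geometric decomposition of the energy could be of use at finite temperature.

The energy of a configuration $X=\{x_1,..,x_N\}$ is
\begin{equation}\label{energy}
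  \calE_V(X)=\sum_{i<j}V(|x_i-x_j|).
\end{equation}
For sticky discs ($V=+\infty$, $-1$, $0$ for $r<1$, $r=1$, $r>1$), Heitmann and Radin \cite{HR} showed that minimizers are subsets of a copy of the triangular lattice $\calL$ with unit spacing, whose density is
$$
  \rho_*=2/\sqrt3 .
$$
For softer potentials see \cite{Radin, Theil, DD}, and for the formation of a macroscopic body see \cite{AFS}. At positive temperature the well must have positive width in order to be felt. We consider measurable potentials $V:(0,\infty)\to[-1,+\infty]$ with the following properties.
\begin{itemize}
\item[(V1)] {\it Nearest-neighbour range.} There are $a\le1$ and $\frac43\le b<\sqrt2\,a$ such that $V=+\infty$ on $(0,a)$, $V\le 0$ on $[1,b]$, and $V=0$ on $(b,\infty)$.
\item[(V2)] {\it Unique minimum.} $V(1)=\lim_{r\downarrow1}V(r)=-1$, and $\inf_{|r-1|\ge s}V(r)>-1$ for all $s>0$.
\item[(V3)] {\it Soft well.} $V\le-1+\eps_0$ on $[1,\frac43]$.
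\end{itemize}
Here $\eps_0>0$ is an absolute constant, fixed in Section \ref{S:par}. The inequality $b<\sqrt2\,a$ is the condition of \cite{DF} for the bond graph to be planar. An example, for any sufficiently large exponent $q$, is
$$
  V(r)=\begin{cases}+\infty, & r<1,\\ \bigl(\tfrac52(r-1)\bigr)^q-1, & 1\le r\le \tfrac75,\\ 0, & r>\tfrac75.\end{cases}
$$
Smooth wells with a nondegenerate minimum are also allowed, and so is a sharp dip of depth $\eps_0$ at $r=1$.

On the torus $\T=(\R/L\Z)^2$, at inverse temperature $\beta$ and chemical potential $\lambda$, the partition function and the pressure are
\begin{equation}\label{pressure}
  Z=\sum_{N\ge0}\frac{e^{\beta\lambda N}}{N!}\int_{\T^N}e^{-\beta\calE_V}dx_1\cdots dx_N,
  \qquad p(\beta,\lambda)=\lim_{L\to\infty}\frac{\log Z}{\beta L^2}.
\end{equation}
The limit exists and is convex in $\lambda$, and its derivative is the density. (See \cite[Chapter 3]{Ruelle} for free boundary conditions. By (V1), periodic ones change $\log Z$ only by $O(L)$.) Our main result, Theorem \ref{T:jump}, says that for each $\delta>0$ and all sufficiently large $\beta$ there is a chemical potential $\lambda_c$ with
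\begin{equation}\label{intro:jump}
  \partial_\lambda^-p(\beta,\lambda_c)\le\delta,\qquad |\partial_\lambda^+p(\beta,\lambda_c)-\rho_*|\le\delta .
\end{equation}
Thus there is a {\it first-order phase transition}. Theorem \ref{T:body} describes $N$ particles at any fixed density between $0$ and $\rho_*$. At fixed low temperature, with probability tending to one as $N\to\infty$, all but a small fraction of them have nearly perfect crystalline surroundings and lie in a set $G$ with
\begin{equation}\label{intro:body}
  \mbox{area}(G)\approx N/\rho_*,\qquad \mbox{perimeter}(G)=O(\sqrt N).
\end{equation}
Neither statement follows from energy estimates alone. At fixed temperature the energy exceeds its minimum by an amount of order $N$. That would pay for a mist of crystallites of bounded size, whose number could vary smoothly with $\lambda$.

To our knowledge, no phase transition has previously been proved for identical particles in the continuum with a rotation invariant nearest-neighbour pair potential. The problem of doing so for a reasonable pair potential is an old one; see the introduction of \cite{HJLP} for its history. Known examples rely on a symmetry between two species \cite{RuelleWR}, on the limit of infinite range \cite{LP}, on slow decay in one dimension \cite{Johansson}, on many-body forces \cite{LMP, DR1, DR2}, or on specially shaped molecules \cite{BLRW}. He, Jauslin, Lebowitz and Peled \cite{HJLP} treat a pair interaction of long but finite range which is tied to a fixed partition of space into boxes. The recent preprints \cite{OAI1, OAI2} construct radial potentials in three dimensions, with integrable tails, whose free energy has a kink in the temperature. For general attractive potentials, Jansen \cite{Jansen} proved a crossover from low to high density in the limit $\beta\to\infty$. Orientational order at positive temperature has been obtained in models built on a reference lattice \cite{HMR, GT}.

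The standard tool for transitions without symmetry, Pirogov-Sinai theory \cite{PS, Zahradnik}, rests on a convergent expansion for each phase. No such expansion is known for a solid in the continuum, which has massless phonons, dislocations and a continuum of orientations. Our strategy avoids any description of the solid on large scales:
$$
  \mbox{curvature}\longrightarrow\mbox{grain boundaries}\longrightarrow\mbox{domain bounds}\longrightarrow\mbox{density jump}.
$$
The starting point is the identity $\calE_V=-3N+P+3\chi+\mu+\calE_{e\ell}$ of \cite{DF}, in which $P$, $\chi$, $\mu$ are the perimeter, Euler characteristic and defect measure of the bond graph and $\calE_{e\ell}$ is the elastic energy. In Section \ref{S:geo} we localize it to
$$
  \calE_V(X)=-3N+\sum_{x\in X}e(x),\qquad e(x)\ge0 .
$$
Because curvature cancels, a triangulated region carries only elastic energy, even if it contains particles with five or seven neighbours. In Section \ref{S:gb} we use this to join {\it any} two copies of $\calL$ at a cost far below that of a free surface. Hence a piece of solid can be implanted cheaply into a sample of a dense Gibbs measure, whatever the orientations of the two may be. Together with Shearer's entropy inequality \cite{CGFS} (Section \ref{S:entropy}), this bounds the partition function of the piece by $\exp(\beta p\cdot\mbox{area})$, up to a surface term too small to compete with the energy of a solid-gas interface (Section \ref{S:cut}). A convexity argument then forces the jump (Section \ref{S:main}).

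The crystalline order which we establish is local: it holds to any prescribed accuracy on any prescribed scale, once the temperature is low enough. Periodic Gibbs states are excluded in two dimensions under very general assumptions \cite{Richthammer}, and we do not prove orientational long-range order. Narrow wells and the Lennard-Jones potential are not covered; see Section \ref{S:concl}.

\section{Geometry and energy of soft-disc configurations}\label{S:geo}
Throughout the paper, $C$ denotes absolute constants which may change from line to line. In particular they do not depend on $V$; note that (V1) implies $0.94<a\le1$ and $b<1.42$. We write $|U|$ for the area of a set, $\sharp$ for cardinality, and $B(z,R)$ for an open disc. The side $L$ of the torus is always large. This section uses only (V1) and (V2).

\subsection{Configurations}
A {\it configuration} is a locally finite subset $X$ of $\T$ or $\R^2$. It is {\it admissible} if its points are at least $a$ apart, and only such configurations carry Gibbs weight. An admissible configuration has at most $CR^2$ particles in a disc of radius $R\ge1$.

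By a {\it lattice} we mean a rotated and translated copy of $\calL$. We say that $X$ is {\it $s$-close} to a lattice $\calL'$ in a set $U$ if every point of $X\cap U$ is within distance $s$ of $\calL'$ and every point of $\calL'\cap U$ is within distance $s$ of $X$. If this holds for some lattice, $X$ is {\it $s$-crystalline} in $U$.

\subsection{Bonds, triangles and corners}
Let $X$ be admissible. A {\it bond} is a pair of particles at distance at most $b$, drawn as a segment. Bonds do not cross \cite{DF}, because a convex quadrilateral with sides $\ge a$ has a diagonal $\ge\sqrt2\,a$. No particle lies in the interior of a bond, since $b<2a$.

A {\it triangle} is spanned by three mutually bonded particles. It contains no further particle, as such a particle would see one side at an angle $\ge2\pi/3$, making that side $\ge\sqrt3\,a$. Consequently no bond enters a triangle. We denote the union of all closed triangles by $\Omega$.

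The bonds at a particle $x$ of degree $\deg x\ge1$ divide the full angle into $\deg x$ {\it corners}. A corner is {\it closed} if it is an interior angle of a triangle, and {\it open} otherwise. Each triangle accounts for exactly three closed corners. If a corner between bonds $\{x,y\}$ and $\{x,z\}$ has angle at most $\pi/3$, then $|y-z|\le\max\{|x-y|,|x-z|\}\le b$. Therefore
\begin{equation}\label{open}
  \mbox{every open corner has angle greater than }\pi/3 .
\end{equation}

\subsection{A local Gauss-Bonnet formula}
Put $\kappa(x)=3$ if $x$ is isolated, and otherwise
$$
  \kappa(x)=\frac{3}{2\pi}\sum_{\mbox{\scriptsize open corners at }x}\Bigl(\mbox{angle}-\frac\pi3\Bigr).
$$
By \eqref{open}, $0\le\kappa(x)\le3$. The value of $\kappa(x)$ depends only on the particles within distance $b$ of $x$. The {\it local energy} of a particle and of a set are
$$
  e(x)=\kappa(x)+\frac12\sum_{y:\,0<|x-y|\le b}\bigl(V(|x-y|)+1\bigr),\qquad e(U)=\sum_{x\in X\cap U}e(x).
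$$
We call $V(|x-y|)+1\ge0$ the {\it elastic energy} of the bond $\{x,y\}$.

\begin{proposition}\label{P:GB} (Local energy decomposition) For every admissible configuration in $\T$,
\begin{equation}\label{H}
  H(X):=\calE_V(X)+3\,\sharp X=\sum_{x\in X}e(x).
\end{equation}
\end{proposition}
\noindent{\bf Proof} If $\deg x\ge1$, the sum of $\frac3{2\pi}(\mbox{angle}-\frac\pi3)$ over {\it all} corners at $x$ equals $3-\frac12\deg x$. When we sum over $x$, the three corners of each triangle cancel, because their angles add up to $\pi$. Hence $\sum_x\kappa(x)=3\,\sharp X-\sharp\{\mbox{bonds}\}$. Adding the elastic energy gives \eqref{H}. \qed
\\[2mm]
We set $H=+\infty$ on inadmissible configurations.

A particle $x$ is called {\it $r$-enclosed} if there are particles $y_1,..,y_m=y_0$ such that every triple $(x,y_{i-1},y_i)$ is positively oriented and has mutual distances at most $r$. The corresponding sectors cover all directions at $x$. So if $X$ is admissible and $r\le b$, then
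\begin{equation}\label{enclosed}
  x\mbox{ is $r$-enclosed}\ \Longrightarrow\ \kappa(x)=0\mbox{ and all bonds at $x$ have length}\le r .
\end{equation}

\subsection{Perimeter and rigidity}
The next two lemmas show that the local energy controls both the boundary of $\Omega$ and the deviation from a lattice.

\begin{lemma}\label{L:per} (Energy bounds perimeter) If a bond $\{x,y\}$ lies in $\partial\Omega$, then $\kappa(x)+\kappa(y)\ge\frac{3}{40\pi}$. In particular, the length of $\partial\Omega$ in a set $U$ is at most $C$ times the local energy of the $2$-neighbourhood of $U$.
\end{lemma}
\noindent{\bf Proof} On one side of the bond there is no triangle, so the corners at $x$ and $y$ on that side are open. Suppose that both have angle at most $\frac\pi3+\frac1{20}$, and let $\{x,x'\}$ and $\{y,y'\}$ be their other bonds. By \eqref{open}, both $x'$ and $y'$ are within distance $b-a+\frac b{20}$ of the apex of the equilateral triangle erected over $[x,y]$ on that side. Thus
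$$
  |x'-y'|\le\bigl(2(\sqrt2-1)+\tfrac{\sqrt2}{10}\bigr)a<a .
$$
So $x'=y'$, and there is a triangle after all, a contradiction. The second assertion follows because degrees are bounded. \qed

\begin{lemma}\label{L:rigid} (Local rigidity) For all $R\ge1$ and $s>0$ there is $\zeta=\zeta(V,R,s)\in(0,1]$ with the following property. If $X$ is admissible and $e(x)<\zeta$ for all $x\in X\cap B(z,R+5)$, then $X$ is empty or $s$-crystalline in $B(z,R)$.
\end{lemma}
\noindent{\bf Proof} Otherwise there are counterexamples $X_j$ with $z=0$ and $\zeta=1/j$. By (V2), the lengths of all bonds at particles in $B(0,R+5)$ tend to $1$ uniformly. An open corner has angle at least $\pi$, or else the endpoints of its two bonds are more than $b\ge\frac43$ apart. In either case its angle stays away from $\pi/3$. Hence for large $j$ no particle in $B(0,R+5)$ is isolated or has an open corner. Each particle in $B(0,R+3)$ is therefore surrounded by six triangles whose sides tend to $1$.

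Along a subsequence, $X_j\cap B(0,R+5)$ converges to an admissible set $X_\infty$ which meets $\overline{B(0,R)}$. Every point of $X_\infty\cap B(0,R+2)$ is the centre of a regular unit hexagon with vertices in $X_\infty$. One such hexagon determines a lattice $\calL'$, and the hexagons at neighbouring points determine the same lattice. The points of $\calL'$ in a disc form a connected graph: from any of them one can step closer to the centre until a nearest point is reached, and nearest points are mutually adjacent. Hence $\calL'\cap B(0,R+2)\subset X_\infty$. Since $\calL'$ has covering radius $1/\sqrt3<a$, there is no other point of $X_\infty$ in $B(0,R+1)$. So $X_j$ is $s$-close to $\calL'$ in $B(0,R)$ for large $j$, a contradiction. \qed

\section{Joining two crystals}\label{S:gb}
For sticky discs, a generic grain boundary costs as much as two free surfaces \cite{FKS}. We now show that the situation is entirely different if bonds may be stretched by a third. No bond will be compressed, since the hard core may sit at $r=1$.

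In this section $x=(x_1,x_2)$ and $\up=(0,1)$. Let $h\ge10$. An {\it $(h,g)$-layer} from a lattice $\calL'$ to a lattice $\calL''$ is a configuration in $\R^2$ such that
\begin{itemize}
\item all distances are at least $1$,
\item it coincides with $\calL'$ in $\{x_2\le5\}$ and with $\calL''$ in $\{x_2\ge h-5\}$,
\item every vertical strip of width $w\ge h$ contains at most $gw$ particles which are not $1.32$-enclosed.
\end{itemize}
It remains a layer if $h$ is increased. Layers with a common intermediate lattice can be stacked, and then both $h$ and $g$ add up.

\begin{proposition}\label{P:layer} (Almost triangulated grain boundaries) For every $g>0$ there is $h_0(g)$ such that any two lattices are joined by an $(h,g)$-layer, for every $h\ge h_0(g)$.
\end{proposition}
\noindent{\bf Proof}

{\bf Step 1: A perfect wall.} We use the coincidence boundary known in materials science as $\Sigma7$, which is a chain of fivefold and sevenfold sites (see \cite{YL} for its dual in graphene). Write $[i,j]=(i,\sqrt3\,j)/\sqrt{28}$ and let
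$$
  \calL_\pm=\{[i,j]\,:\,i,j\in\Z,\ i\pm5j\equiv0 \bmod 14\}.
$$
Then $\calL_+$ is a lattice with unit vectors $\pm[-5,1]$, $\pm[4,2]$, $\pm[-1,3]$, and $\calL_-$ is its mirror image in the horizontal axis. The rotation taking $[1,3]$ to $[-1,3]$ maps $\calL_-$ onto $\calL_+$. Its angle $\phi$ satisfies $2\cos\phi=13/7$. This is not an algebraic integer, so $\phi/\pi$ is irrational.

Take all unit triangles of $\calL_+$ in the closed upper half plane. Their lower boundary is the periodic repetition, with period $[14,0]$, of the polygon $[-14,0]$, $[-10,2]$, $[-5,1]$, $[0,0]$. The remaining neighbours of the site $[-5,1]$ are
$$
  q_0=[0,0],\quad q_2=[-10,2],\quad q_3=[-1,3],\quad q_4=[-6,4].
$$
Move $[-5,1]$ to the point $q=(-1,0)$ on the axis, and do the same in each period. Seen from $q$, the points $q_0,q_3,q_4,q_2$ lie at angles of about $0^\circ$, $50^\circ$, $96^\circ$, $144^\circ$, so no triangle is reversed. Now add the mirror image of the whole figure, denoting reflected points by a bar. One kite per period remains uncovered, with vertices $[-14,0]$, $q_2$, $q$, $\bar q_2$. Divide it along $[q_2,\bar q_2]$. The result is a triangulation of the plane, which we call the {\it wall}; see Figure \ref{F:wall}.

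\begin{figure}[ht]
\begin{center}
\begin{tikzpicture}[x=0.189cm,y=0.3273cm]
\clip (-29,-7.4) rectangle (21,7.4);
\foreach \xo in {-42,-28,-14,0,14,28}{\foreach \sg in {1,-1}{
  \foreach \xa/\ya in {4/2,-1/3,-6/4,3/5,-2/6,-7/7}{
    \draw[gray] (\xo+\xa,\sg*\ya)--++(-5,\sg);
    \draw[gray] (\xo+\xa,\sg*\ya)--++(4,2*\sg);
    \draw[gray] (\xo+\xa,\sg*\ya)--++(-1,3*\sg);}
  \draw[gray] (\xo+4,2*\sg)--(\xo,0)--(\xo-1,3*\sg);
  \draw[gray] (\xo,0)--(\xo-5.29,0);
  \draw[very thick] (\xo-10,2*\sg)--(\xo-5.29,0)--(\xo-6,4*\sg);
  \draw[very thick] (\xo-5.29,0)--(\xo-1,3*\sg);
  \draw[very thick] (\xo+4,0)--(\xo+4,2*\sg);}}
\node[fill=white,inner sep=1pt] at (-5.29,0) {$q$};
\node[fill=white,inner sep=1pt] at (0,0) {$q_0$};
\node[fill=white,inner sep=1pt] at (-10,2) {$q_2$};
\node[fill=white,inner sep=1pt] at (-10,-2) {$\bar q_2$};
\node[fill=white,inner sep=1pt] at (-1,3) {$q_3$};
\node[fill=white,inner sep=1pt] at (-6,4) {$q_4$};
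\end{tikzpicture}
\end{center}
\caption{The wall. Thin edges have length $1$, thick edges have length between $1$ and $1.32$.}\label{F:wall}
\end{figure}

Up to symmetry, the edges of length different from $1$ have squared lengths
\begin{gather*}
  |q-q_2|^2=5-\tfrac{10}{\sqrt7}=1.220..,\qquad |q-q_3|^2=2-\tfrac1{\sqrt7}=1.622..,\\
  |q-q_4|^2=4-\tfrac6{\sqrt7}=1.732..,\qquad |q_2-\bar q_2|^2=\tfrac{12}7=1.714..\,.
\end{gather*}
All of these are below $1.32^2=1.7424$, so every particle is $1.32$-enclosed. Moreover all distances are at least $1$. Indeed, rows whose indices $j$ differ by $4$ or more are at least $\sqrt{12/7}$ apart, two unmoved points in the same closed half plane belong to one lattice, and the points closest to $q$ in the rows $j=0,2,3$ are $q_0,q_2,q_3$. At distance more than $1$ from the axis, the wall agrees with $\calL_+$ above and with $\calL_-$ below.

{\bf Step 2: Rotation by $\phi$ across any direction.} Let $\calC$ be the triangular lattice of spacing $\sqrt7$ generated by $[14,0]$ and its rotation by $\pi/3$. Both $\calL_+$ and $\calL_-$ are invariant under translations by $\calC$ and under rotation by $\pi/3$. So every oriented line through two neighbouring points of $\calC$ carries a copy of the wall, with $\calL_+$ on its left and $\calL_-$ on its right.

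Given a lattice $\calL'$, rotate and translate this picture so that $\calL_-$ becomes $\calL'$. Two shortest vectors $u,u'$ of $\calC$, at an angle of $\pi/3$, then satisfy $u_1,u_1'>1$ and $u_2\ge0>u_2'$. Let $m\ge10$ be an integer. Choosing each step so as to head for the line $x_2=5m$, we find a two-sided infinite path in $\calC$, with steps $mu$ and $mu'$, which stays in $\{|x_2-5m|\le3m\}$. Place $\calL_-$ below the path and $\calL_+$ above it. Within distance $1$ of each segment use the corresponding wall instead, and delete all particles within distance $10$ of a vertex of the path.

Consecutive segments meet at an angle of at least $2\pi/3$. Therefore, in the disc of radius $2$ around any remaining particle, the configuration is part of a single wall or lattice, and nothing is missing unless the particle is within distance $12$ of a vertex. We have obtained a $(10m,C/m)$-layer from $\calL'$ to a lattice whose orientation differs by $\phi$.

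{\bf Step 3: Small angles and translations.} Let $0<\vartheta\le10^{-3}$, and let $\calL_1,\calL_2$ be any two lattices which each have a unit vector within angle $\vartheta$ of $\up$. We construct a $(1/\vartheta,C\vartheta)$-layer between them.

Divide the strip $\{0\le x_2\le300\}$ into rectangles of length $1/\vartheta$. For one such rectangle choose $z\in\calL_1$ inside it and $z'\in\calL_2$ with $|z'-z-20\up|\le1$. There is a rotation $R_\alpha$ with $|\alpha|\le2\vartheta$ such that $x\mapsto z'+R_\alpha(x-z)$ maps $\calL_1$ onto $\calL_2$. Let $f(x)$ equal $0$ for $x_2\le5$, equal $1$ for $x_2\ge255$, and be affine in between. On $B(z,2/\vartheta)$ define
$$
  \Psi(x)=z+f(x)(z'-z)+R_{f(x)\alpha}(x-z).
$$
Then
\begin{equation}\label{Psi}
  \Psi(y)-\Psi(x)=R_{f(x)\alpha}(y-x)+\bigl(f(y)-f(x)\bigr)v,\qquad \Psi(x)-x=f(x)v',
\end{equation}
where the vectors $v=v(x,y)$ and $v'=v'(x)$ are within distance $1+2|\alpha|/\vartheta\le5$ of $20\up$. In particular $\Psi-\mbox{id}$ has Lipschitz constant at most $2\vartheta+\frac{25}{250}<\frac18$. So unit triangles keep their orientation, their sides stay below $1.32$, and distances $\ge\sqrt3$ stay above $1$.

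Unit distances do not decrease. To see this, let $x,y$ be neighbours in $\calL_1$ with $y_2>x_2$. The unit vector $R_{f(x)\alpha}(y-x)$ has vertical component at least $\sin(\frac\pi6-3\vartheta)>\frac13$, so its scalar product with $v$ is at least $\frac{20}3-5>0$. As $f(y)\ge f(x)$, \eqref{Psi} gives $|\Psi(y)-\Psi(x)|\ge1$.

Fill the rectangle with the image of $\calL_1$ under $\Psi$. By \eqref{Psi}, this agrees with $\calL_1$ for $x_2\le5$ and with $\calL_2$ for $x_2\ge280$. Do so in every rectangle, use $\calL_1$ below the strip and $\calL_2$ above it, and delete the particles with $5<x_2<295$ which are within distance $1$ of a vertical side. Only $C$ particles per rectangle fail to be enclosed, as required.

{\bf Step 4: Stacking.} Choose $\vartheta$ so that $C\vartheta\le g/3$ in Step 3. As $\phi/\pi$ is irrational, there is $j_0=j_0(\vartheta)$ such that at most $j_0$ rotations by $\phi$ bring any direction within $\vartheta$ of $\up$. Choose $m$ so that $Cj_0/m\le g/3$ in Step 2. At most $j_0$ layers from Step 2 lead upwards from $\calL'$ to a lattice $\calL_1$ as in Step 3. At most $j_0$ such layers, turned by $\pi$, lead downwards from $\calL''$ at height $h$ to a lattice $\calL_2$ as in Step 3. If $h\ge h_0(g):=20mj_0+1/\vartheta$, Step 3 joins $\calL_1$ to $\calL_2$ in the remaining space. \qed
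\\[2mm]
At positive temperature the two crystals are not exact, and we need a set of fillings of positive measure. Fix numbers
\begin{equation}\label{hwls}
  w\ge h\ge h_0(g),\qquad 0<\ell\le\tfrac1{200},\qquad 0<s\le\ell^2/(16w).
\end{equation}
A {\it window} is a segment of length $w$ together with one of its two sides. Its {\it frame} is the closed $w\times4$ rectangle erected on that side. For a configuration $X$, the window has
\begin{itemize}
\item {\it type $+$} if, in the frame, $X$ is $s$-close to a lattice which has no point within distance $\ell$ of the segment,
\item {\it type $-$} if the frame contains no particle.
\end{itemize}
A window may have neither type. Since $2s<\ell$, in the first case a particle and its lattice site lie on the same side of the segment. So both properties depend only on the particles on the chosen side.

\begin{lemma}\label{L:fill} (Filling a gap) Assume (V1)--(V3) and \eqref{hwls}. Let $X$ be admissible with no particle in $\Pi=(0,w)\times(0,h)$, and let the two horizontal sides of $\Pi$, with their frames outside $\Pi$, have type $+$. Then there are at most $Chw$ disjoint discs of radius $s$ in $[2,w-2]\times(0,h)$ such that, whenever $Y$ consists of one point from each disc,
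\begin{itemize}
\item[(i)] every point of $Y$ has distance at least $1$ from the rest of $X\cup Y$,
\item[(ii)] all but $C(gw+h)$ particles of $X\cup Y$ in $[0,w]\times[-2,h+2]$ are $\frac43$-enclosed,
\item[(iii)] the bonds with an endpoint in $Y$ have total elastic energy at most $C(gw+h+\eps_0hw)$.
\end{itemize}
\end{lemma}
\noindent{\bf Proof} Let $\calL'$ and $\calL''$ be the lattices of the lower and the upper window. Let $Y_0$ be an $(h,g)$-layer from $\calL'+\frac\ell2\up$ to $\calL''-\frac\ell2\up$, and let $Y_1=Y_0\cap([3,w-3]\times[0,h])$. The centres of the discs are obtained by dilating $Y_1$ by the factor $1+2s$ about the centre of $\Pi$. This moves each point by at most $2sw\le\ell^2/8$, and it ensures that the points of $Y$ are at least $1$ apart.

A point of $Y_1$ of height at most $5$ has the form $y+\frac\ell2\up$ with $y\in\calL'$ and $y_2>\ell$. In particular its disc lies in $\Pi$. A particle of $X$ within distance $b$ of this disc lies in the lower frame, hence within $s$ of some $x\in\calL'$ with $x_2<0$. We have
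$$
  |y+\tfrac\ell2\up-x|^2\ge1+\ell(y_2-x_2)\ge1+\ell^2 .
$$
So this distance exceeds $1+\ell^2/3$, whereas the displacements add up to at most $\ell^2/8+2s\le\ell^2/4$. The upper side is treated in the same way. This proves (i).

Each particle of $X\cup Y$ in $[6,w-6]\times[-2,h+2]$ is within $\ell$ of a point of $Y_0$. Each point of $Y_0$ in $[4,w-4]\times[-\frac72,h+\frac72]$ is within $\ell$ of a particle of $X\cup Y$. Moving the vertices of a triangle with sides in $[1,1.32]$ by at most $\frac1{200}$ preserves its orientation and leaves its sides below $\frac43$. Since at most $Ch$ particles lie near the vertical sides of $\Pi$, (ii) follows.

Finally, by (i), \eqref{enclosed} and (V3), a bond at a $\frac43$-enclosed particle of $Y$ has elastic energy at most $\eps_0$. By (i) and (V1), any other bond with an endpoint in $Y$ has elastic energy at most $1$. This gives (iii). \qed

\section{Entropy and the pressure}\label{S:entropy}
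Let $dX=\sum_N\frac1{N!}dx_1\cdots dx_N$ be the usual reference measure on configurations. It factorizes over disjoint regions, and the configurations in $U$ have total mass $e^{|U|}$. We shift the chemical potential to $t=\lambda+3$. By \eqref{H}, the Gibbs measure on $\T$ and the finite-volume pressure are
$$
  \PP_t(dX)=Z_t^{-1}e^{-\beta(H(X)-t\,\sharp X)}dX,\qquad p_L(t)=\frac{\log Z_t}{\beta L^2}.
$$
The measure $\PP_t$ is translation invariant, and we write $\E_t$ for its expectation. The function $p_L$ is smooth and convex, with $p_L'(t)=\E_t\sharp X/L^2$. Since $H\ge0$, $H(\emptyset)=0$ and $\sharp X\le CL^2$,
\begin{equation}\label{pbound}
  0\le p_L(t)\le\beta^{-1}+C|t| .
\end{equation}

For $U\subset\T$, let $H_U(X)$ be the elastic energy of the bonds with both endpoints in $U$, plus the sum of $\kappa(x)$ over the particles at distance more than $2$ from $\T\setminus U$. We set $H_U(X)=+\infty$ if $X\cap U$ is inadmissible. This quantity depends only on $X\cap U$, and for admissible $X$
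\begin{equation}\label{HU}
  0\le H_U(X)\le e(U).
\end{equation}

The next proposition says that, on average over boundary conditions drawn from the Gibbs measure, the free energy of a domain obeys the bulk bound with no surface correction at all.

\begin{proposition}\label{P:entropy} (Entropy bound for arbitrary domains) Divide $\T$ into a grid of equal squares, let $U$ be a union of some of them, and let $W=\T\setminus U$. For a configuration $\omega$ in $W$ with $H_W(\omega)<\infty$ put
$$
  Z_U(\omega)=\int_{Y\subset U}e^{-\beta(H(Y\cup\omega)-H_W(\omega)-t\,\sharp Y)}\,dY .
$$
Then $\E_t\log Z_U(X\cap W)\le\beta\,p_L(t)\,|U|$.
\end{proposition}
\noindent{\bf Proof} For a union $A$ of grid squares let $f_A$ be the density of the law of $X\cap A$, and let $S(A)=-\E_t\log f_A(X\cap A)$. These entropies are finite, because the densities are bounded and the reference measure is finite. We first recall the proof of Shearer's inequality \cite{CGFS} in the form
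\begin{equation}\label{shearer}
  S(W)\ge\frac{|W|}{L^2}\,S(\T).
\end{equation}
Enumerate the squares as $A_1,A_2,...$, and let $c_i=S(A_1\cup..\cup A_i)-S(A_1\cup..\cup A_{i-1})$ be the conditional entropy of $X\cap A_i$ given the earlier squares. Conditioning on fewer squares can only increase a conditional entropy. So the chain rule gives $S(W)\ge\sum_{A_i\subset W}c_i$. Apply this to all grid translates of $W$, which have equal entropy, and average. This yields \eqref{shearer}.

Now $f_W(\omega)=Z_t^{-1}e^{-\beta(H_W(\omega)-t\,\sharp\omega)}Z_U(\omega)$. By \eqref{HU}, \eqref{shearer} and translation invariance,
\begin{align*}
  \E_t\log Z_U(X\cap W)&=\log Z_t-S(W)+\beta\,\E_t\bigl(H_W(X)-t\,\sharp(X\cap W)\bigr)\\
  &\le\log Z_t-\frac{|W|}{L^2}\Bigl(S(\T)-\beta\,\E_t\bigl(H(X)-t\,\sharp X\bigr)\Bigr).
\end{align*}
The last bracket equals $\log Z_t$, and the assertion follows. \qed

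\section{Cutting and refilling a configuration}\label{S:cut}
We now cut a configuration along its long interfaces into a dense and a dilute part, and estimate each part by implanting it into a Gibbs sample of the same kind.

\subsection{Parameters}\label{S:par}
The parameters are chosen in the following order. Constants denoted by $C$ do not depend on any of them.
\begin{enumerate}
\item $\tau\in(0,10^{-2})$ is an absolute constant. It is subject to finitely many conditions of the form $C\tau\le1$ which appear below.
\item $g=\tau^2$, \ $h=\lceil h_0(g)\rceil$, \ $w=\lceil h/\tau^2\rceil$, \ $\ell=1/\lceil w/\tau^2\rceil$, and
$$
  \eps_0=\tau^2/h .
$$
These are absolute constants too. With them, the bounds in Lemma \ref{L:fill} (ii), (iii) become $C\tau^2w$.
\item $V$ is any potential satisfying (V1)--(V3), and $\delta\in(0,\tau^2]$ is arbitrary.
\item $s=\min\{\delta,\ell^2/(16w)\}$, and $\zeta=\zeta(V,3w,s)$ is given by Lemma \ref{L:rigid}. The length $n$ is a multiple of $10w$ with $n\ge\delta^{-2}$ and $n\ge w^2/(\tau^2\zeta)$.
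\item $t_0\in(0,\tau^2/n]$ is sufficiently small, then $\beta$ is sufficiently large, and finally $L$ is sufficiently large, each in terms of everything chosen before.
\end{enumerate}
We assume that $M=L/n$ is an integer. This is no restriction. It can be arranged by multiplying $\ell,h,w,n$ by a common factor in $[1,2]$ and using Lemma \ref{L:rigid} with doubled radii, which only changes the constants $C$.

\subsection{Blocks}
Divide $\T$ into $M^2$ squares of side $n$, called {\it blocks}. Two blocks are {\it adjacent} if they share a side or a vertex. For a block $Q$ let $Q^*$ be the concentric square of side $3n/2$. Given an admissible configuration, we call $Q$ {\it bad} if $e(Q^*)>\tau n$, and {\it good} otherwise.

A {\it grid window} is a window whose segment is $[iw,(i+1)w]\times\{j\ell\}$ or $\{j\ell\}\times[iw,(i+1)w]$ with $i,j\in\Z$. There are at most $Cn^2/(w\ell)$ of them in a block.

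\begin{lemma}\label{L:sign} (Good blocks have a sign) For each good block $Q$, one of the sets $Q\setminus\Omega$ and $Q\cap\Omega$ has area at most $C\tau^2n^2$. Put $\sigma(Q)=+1$ in the first case and $\sigma(Q)=-1$ in the second. Adjacent good blocks have the same sign. In a block of sign $\pm1$, all but a fraction $C\tau^2$ of the grid windows have type $\pm$.
\end{lemma}
\noindent{\bf Proof} Let $Q'$ be the concentric square of side $5n/4$. By Lemma \ref{L:per}, $\partial\Omega$ has length at most $C\tau n$ in $Q'$. The relative isoperimetric inequality in a square gives
$$
  \min\{|Q'\setminus\Omega|,|Q'\cap\Omega|\}\le C\tau^2n^2 .
$$
For adjacent blocks the squares $Q'$ overlap in area at least $n^2/16$. This proves the first two assertions.

Divide $Q$ into cells of side $w$. Call a cell solid if $X$ is $s$-crystalline in the disc of radius $3w$ about its centre, and void if this disc is empty. Solid cells lie in $\Omega$ and void cells are disjoint from it. By Lemma \ref{L:rigid}, at most $Ce(Q^*)/\zeta\le C\tau^2n^2/w^2$ cells are neither. Hence all but a fraction $C\tau^2$ of the cells are solid if $\sigma(Q)=+1$, and void if $\sigma(Q)=-1$.

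All grid windows in a void cell have type $-$. In a solid cell they have type $+$, unless they pass within $\ell$ of a point of the approximating lattice. This excludes at most $Cw^2$ out of at least $w/\ell$ windows, a fraction $Cw\ell\le C\tau^2$. \qed
\\[2mm]
The square in $\tau^2$ is essential. Each bad block will gain an energy of order $\tau n$ and cause errors of order $\tau^2n$.

We put $\sigma(Q)=0$ for bad blocks. A good block is {\it perfect} if $X$ is $s$-crystalline or empty in the disc of radius $2n$ about its centre. A perfect block of sign $-1$ is empty. The number of particles in a perfect block of sign $+1$ differs from $\rho_*n^2$ by at most $Cn\le C\delta^2n^2$. Let $J$ be the number of blocks which are not perfect.

\begin{lemma}\label{L:apriori} (A dilute and a dense Gibbs measure) For $|t|\le t_0$,
\begin{equation}\label{J}
  \PP_t(J>\delta^2M^2)\le e^{-L^2},\qquad \E_tJ\le2\delta^2M^2,\qquad p_L'(t)\le\rho_*+\delta .
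\end{equation}
Moreover there are $t_-<t_+$ in $[-t_0/2,t_0/2]$, depending on $\beta$ and $L$, with
\begin{equation}\label{tpm}
  p_L'(t_-)=\delta,\qquad p_L'(t_+)=\rho_*-\delta .
\end{equation}
Under $\PP_{t_\pm}$, a given block is perfect of sign $\pm1$ with probability at least $1-C\delta$, and a given grid window has type $\pm$ with probability at least $1-C\tau^2$.
\end{lemma}
\noindent{\bf Proof} By Lemma \ref{L:rigid} with $R=2n$, the inequality $J>\delta^2M^2$ implies $H\ge cL^2$, where $c>0$ does not depend on $t_0,\beta,L$. As $Z_t\ge1$, this event has probability at most $\exp((1+C\beta t_0-\beta c)L^2)$, which is below $e^{-L^2}$ for small $t_0$ and large $\beta$. The bound on $\E_tJ$ follows. Counting particles block by block then gives $p_L'(t)\le\rho_*+C\delta^2\le\rho_*+\delta$.

For small $u>0$, take the points of $(1+2u)\calL$ in a square of side $L-2$, and place one particle within distance $u$ of each. Such configurations have at least $(\rho_*-Cu)L^2-CL$ particles and satisfy $H\le CL+CL^2\sup_{[1,1+4u]}(V+1)$. They form a set of measure at least $(\pi u^2)^{CL^2}$. Using (V2), choose $u$ small, and then $\beta$ and $L$ large. We obtain $p_L(t_0/2)\ge(\rho_*-\delta/2)t_0/2$. By convexity and \eqref{pbound},
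$$
  p_L'(t_0/2)\ge\rho_*-\frac\delta2-\frac2{\beta t_0}>\rho_*-\delta,\qquad p_L'(-t_0/2)\le\frac2{\beta t_0}<\delta .
$$
This gives $t_\pm$. By \eqref{J}, $p_L'(t)/\rho_*$ differs by at most $C\delta^2$ from the probability that a given block is perfect of sign $+1$. So \eqref{tpm} implies the statement on blocks. The statement on windows follows from Lemma \ref{L:sign} and translation invariance, since $\delta\le\tau^2$. \qed
\\[2mm]
The theorems will follow once we know that $t_+-t_-\to0$ as $L\to\infty$.

\subsection{Contours}
A {\it contour} is a connected component $\Gamma$ of the set of bad blocks, with respect to adjacency. Its {\it size} is the side length, counted in blocks, of a smallest square $\Box_\Gamma$ of blocks containing it. The size is at most $\sharp\Gamma$. As in \cite{Zahradnik}, we treat small and large contours differently. For an integer $1\le k\le M/4$ let $\calB_k$ be the set of blocks in contours of size at least $k$, and let
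$$
  T_k=\sum_{1\le j<k}\sharp\calB_j .
$$

\begin{lemma}\label{L:erase} (Erasing small contours) There is a function $\sigma_k$ with values $\pm1$ on the blocks outside $\calB_k$ such that
\begin{itemize}
\item[(i)] $\sigma_k$ takes equal values on blocks which share a side,
\item[(ii)] $\sigma_k=\sigma$ on the blocks adjacent to $\calB_k$,
\item[(iii)] $\sigma_k\ne\sigma$ on at most $T_k$ blocks.
\end{itemize}
\end{lemma}
\noindent{\bf Proof} Let $\Gamma$ be a contour of size less than $k$. To an ordered pair $(Q_1,Q_2)$ of blocks sharing a side, assign $\sigma(Q_2)-\sigma(Q_1)$ if one of them belongs to $\Gamma$, and $0$ otherwise. These increments sum to zero around every $2\times2$ square of blocks. Indeed, if the square meets $\Gamma$, then all its bad blocks are in $\Gamma$ and all its good blocks have the same sign, so all four increments are those of $\sigma$. Hence on $\Box_\Gamma$, enlarged by one ring of blocks, they are the increments of a function $\psi_\Gamma$. This function is constant on the ring. We normalize it to vanish there, and extend it by zero.

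Put $\sigma_k=\sigma-\sum_\Gamma\psi_\Gamma$, the sum being over the contours of size less than $k$. Then (i) holds. Now take a contour of size at least $k$, together with all blocks adjacent to it. This set is connected through sides, is disjoint from each small $\Gamma$, and is not contained in $\Box_\Gamma$. So $\psi_\Gamma$ vanishes on it, which proves (ii). Outside the squares $\Box_\Gamma$ we have $\sigma_k=\sigma$, and these squares contain at most $\sum_\Gamma\mbox{size}(\Gamma)\,\sharp\Gamma\le T_k$ blocks. This is (iii).

If $\calB_k\ne\emptyset$, then (i) and (ii) show that $\sigma_k$ has values $\pm1$. If $\calB_k=\emptyset$, then $\sigma_k$ is constant. Should the constant differ from $\pm1$, the squares $\Box_\Gamma$ cover the torus, and we may replace it by $+1$. \qed
\\[2mm]
We call a block {\it $k$-regular} if it is perfect, is not adjacent to a bad block, and satisfies $\sigma_k=\sigma$. Then
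\begin{equation}\label{irregular}
  \sharp\{\mbox{blocks which are not $k$-regular}\}\le9J+T_k .
\end{equation}

\subsection{Cuts}
A {\it cut} is a triple $(\calB,\tilde\sigma,d)$. Here $\calB$ is a set of blocks, $\tilde\sigma=\pm1$ is a function on the other blocks with property (i) of Lemma \ref{L:erase}, and $d\in\ell\Z\cap[0.3n,0.4n]$. A cut partitions the torus as
$$
  \T=D\cup\Lambda^+\cup\Lambda^- ,
$$
where $D$ is the $d$-neighbourhood of the blocks of $\calB$ in the maximum norm, and $\Lambda^\pm$ is the part of $\T\setminus D$ on which $\tilde\sigma=\pm1$. We have $|D|\le4n^2\sharp\calB$ and $\partial\Lambda^\pm\subset\partial D$.

The horizontal and vertical lines with coordinates in $n\Z\pm d$ divide $\T$ into rectangles with sides between $n/5$ and $n$. The three sets are unions of such rectangles, and $\partial D$ consists of at most $12\,\sharp\calB$ of their sides. The {\it windows of $\Lambda^\pm$} are the grid windows which lie on these sides, are at distance at least $w$ from their endpoints, and have their frame in the closure of $\Lambda^\pm$. There are at most $Cn\,\sharp\calB/w$ of them. They cover each side of $\partial\Lambda^\pm$ except for two end pieces of length at most $2w$.

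Let $m^\pm(X)$ be the number of windows of $\Lambda^\pm$ which do not have type $\pm$. Up to null sets of configurations, it depends only on $X\cap\Lambda^\pm$.

\begin{lemma}\label{L:shift} (Choosing the cut) For every admissible $X$ and every $k$ there is a $d$ such that the cut $(\calB_k,\sigma_k,d)$ satisfies
\begin{equation}\label{m}
  w\,\bigl(m^+(X)+m^-(X)\bigr)\le C\tau^2n\,\sharp\calB_k .
\end{equation}
\end{lemma}
\noindent{\bf Proof} All windows in question lie in the at most $8\,\sharp\calB_k$ blocks outside $\calB_k$ which are adjacent to it. These blocks are good and satisfy $\sigma_k=\sigma$. Different values of $d$ use different windows. By Lemma \ref{L:sign}, the sum of $m^++m^-$ over all $d$ is therefore at most $C\tau^2n^2\sharp\calB_k/(w\ell)$. There are at least $n/(10\ell)$ values of $d$, so one of them satisfies \eqref{m}. \qed

\begin{proposition}\label{P:domain} (Domain bound) There is an absolute constant $C_1$ such that for every cut and both signs,
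$$
  \int_{X\subset\Lambda^\pm}e^{-\beta(H_{\Lambda^\pm}(X)-t_\pm\sharp X+C_1w\,m^\pm(X))}dX
  \le\exp\Bigl(\beta p_L(t_\pm)|\Lambda^\pm|+C\beta\tau^2n\,\sharp\calB\Bigr).
$$
\end{proposition}
\noindent{\bf Proof} Fix the sign and write $\Lambda=\Lambda^\pm$, $m=m^\pm$. Let $U$ be the $h$-neighbourhood of $\Lambda$ in the maximum norm and let $W=\T\setminus U$. Both are unions of grid squares of side $\ell$, and $|U\setminus\Lambda|\le Chn\,\sharp\calB$. Each window of $\Lambda$ is a side of a $w\times h$ rectangle in $U\setminus\Lambda$, which we call a {\it gap}. The opposite side of the gap is a grid window with its frame in $W$. For a configuration $\omega$ in $W$, let $m'(\omega)$ count those opposite windows which do not have type $\pm$. By Lemma \ref{L:apriori},
\begin{equation}\label{mprime}
  w\,\E_{t_\pm}m'(X\cap W)\le C\tau^2n\,\sharp\calB .
\end{equation}

Let $X\subset\Lambda$ and $\omega\subset W$ have finite energy. We define a set of fillings $Y\subset U\setminus\Lambda$. For the sign $-$ we take only $Y=\emptyset$. For the sign $+$ we apply Lemma \ref{L:fill} in each gap whose two windows have type $+$, and leave the rest of $U\setminus\Lambda$ empty. Fillings of different gaps are at least $4$ apart. Hence $X\cup Y\cup\omega$ is admissible, $\sharp Y\le Chn\,\sharp\calB$, and the set of fillings has measure at least $(\pi s^2)^{Chn\,\sharp\calB}$.

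The difference $H(X\cup Y\cup\omega)-H_\Lambda(X)-H_W(\omega)$ consists of the elastic energy of the bonds with an endpoint in $Y$, and of the terms $\kappa(x)\le3$ for the particles which belong to $Y$ or are within distance $2$ of $\partial\Lambda\cup\partial U$. We distinguish three kinds of contributions.
\begin{itemize}
\item A gap whose two windows have type $\pm$ contributes at most $C\tau^2w$. For the sign $+$ this follows from Lemma \ref{L:fill} and \eqref{enclosed}. For the sign $-$ there are no particles to count.
\item Any other gap is empty and contributes at most $Cw$.
\item The parts of $\partial\Lambda\cup\partial U$ not covered by windows form at most $C\,\sharp\calB$ segments of length at most $Cw$. They contribute at most $Cw\,\sharp\calB\le C\tau^2n\,\sharp\calB$.
\end{itemize}
Thus
$$
  H(X\cup Y\cup\omega)-H_W(\omega)\le H_\Lambda(X)+C_1w\bigl(m(X)+m'(\omega)\bigr)+C\tau^2n\,\sharp\calB .
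$$
Moreover $|t_\pm|\,\sharp Y\le C\tau^2n\,\sharp\calB$, and for large $\beta$ the measure of the fillings is at least $e^{-\beta\tau^2n\,\sharp\calB}$. Let $I$ denote the integral in the statement. Integrating first over $Y$ and then over $X$, we find that at $t=t_\pm$
$$
  \log Z_U(\omega)\ge\log I-C_1\beta w\,m'(\omega)-C\beta\tau^2n\,\sharp\calB .
$$
Now take the expectation in $\omega$, and use Proposition \ref{P:entropy} and \eqref{mprime}. It remains to note that $p_L(t_\pm)|U\setminus\Lambda|\le C\tau^2n\,\sharp\calB$, by \eqref{pbound}. \qed

\subsection{The contour inequality}
From now on let
$$
  \bar t=\tfrac12(t_++t_-),\qquad \eta=\tfrac12(t_+-t_-)\in(0,t_0].
$$
Convexity and \eqref{tpm} give
\begin{equation}\label{convex}
  p_L(t_+)-\eta(\rho_*-\delta)\le p_L(\bar t),\qquad p_L(t_-)+\eta\delta\le p_L(\bar t).
\end{equation}
To each admissible $X$ we associate the cut $(\calB_k,\sigma_k,d)$ with the smallest $d$ satisfying \eqref{m}, and the number
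$$
  F_k(X)=\Bigl(\sharp(X\cap\Lambda^+)-(\rho_*-\delta)|\Lambda^+|\Bigr)+\Bigl(\delta|\Lambda^-|-\sharp(X\cap\Lambda^-)\Bigr).
$$
It measures by how much the dense part is denser than $\PP_{t_+}$ and the dilute part more dilute than $\PP_{t_-}$. A $k$-regular block lies in $\Lambda^+$ or $\Lambda^-$ according to its own sign, and contributes at least $(\delta-C\delta^2)n^2$ to $F_k$. Any block contributes at least $-Cn^2$. By \eqref{irregular},
\begin{equation}\label{F}
  F_k\ge-CL^2,\qquad F_k\ge(\delta-C\delta^2)L^2-Cn^2(J+T_k).
\end{equation}

\begin{proposition}\label{P:contour} (Contour inequality) With $K=n/\ell$, for all $1\le k\le M/4$,
\begin{equation}\label{contour}
  \E_{\bar t}\exp\Bigl(\beta\eta F_k+\frac{\beta\tau n}8\,\sharp\calB_k\Bigr)\le K\exp\bigl(M^2e^{-k}\bigr).
\end{equation}
\end{proposition}
\noindent{\bf Proof} Fix a cut $(\calB,\tilde\sigma,d)$, and let $X$ be a configuration associated with it. Write $X^\pm=X\cap\Lambda^\pm$. The squares $Q^*$ with $Q\in\calB$ lie in $D$ and overlap at most fourfold, so $e(D)\ge\frac14\tau n\,\sharp\calB$. Also $|\bar t|\,\sharp(X\cap D)\le Ct_0n^2\sharp\calB\le C\tau^2n\,\sharp\calB$. Using \eqref{H}, \eqref{HU}, \eqref{m} and $\bar t=t_\pm\mp\eta$, we obtain
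\begin{multline*}
  H(X)-\bar t\,\sharp X-\eta F_k(X)\ge\sum_\pm\Bigl(H_{\Lambda^\pm}(X^\pm)-t_\pm\sharp X^\pm+C_1w\,m^\pm(X^\pm)\Bigr)\\
  +\eta(\rho_*-\delta)|\Lambda^+|-\eta\delta|\Lambda^-|+\Bigl(\frac\tau4-C\tau^2\Bigr)n\,\sharp\calB .
\end{multline*}
Multiply by $-\beta$, exponentiate, and integrate the right hand side without restriction over $X^+$, $X^-$ and $X\cap D$. The last integration gives $e^{|D|}$, which is at most $e^{\beta\tau^2n\,\sharp\calB}$ for large $\beta$. The first two are estimated by Proposition \ref{P:domain}. By \eqref{convex} and $p_L\ge0$, the resulting area terms add up to at most $\beta p_L(\bar t)L^2=\log Z_{\bar t}$. So the cut contributes at most
$$
  \exp\Bigl(\beta\bigl(\tfrac\tau8-\tfrac\tau4+C\tau^2\bigr)n\,\sharp\calB\Bigr)\le\exp\Bigl(-\frac{\beta\tau n}{16}\,\sharp\calB\Bigr)
$$
to the left hand side of \eqref{contour}.

It remains to sum over cuts. There are at most $K/2$ values of $d$. Given $\calB$, there are at most $2\cdot2^{8\sharp\calB}$ functions $\tilde\sigma$. The set $\calB$ is a disjoint union of connected sets with at least $k$ blocks each, and there are at most $M^264^j$ connected sets of $j$ blocks. With $y=2^8e^{-\beta\tau n/16}$, the sum is thus at most
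$$
  K\prod_{\Gamma\ \mathrm{connected},\ \sharp\Gamma\ge k}\bigl(1+y^{\sharp\Gamma}\bigr)\le K\exp\Bigl(M^2\sum_{j\ge k}(64y)^j\Bigr).
$$
For large $\beta$ this is at most $K\exp(M^2e^{-k})$. \qed

\section{A proof of the phase transition}\label{S:main}
We can now show that the density passes from $\delta$ to $\rho_*-\delta$ at a single value of the chemical potential.

\begin{theorem}\label{T:jump} (First-order transition) There is an absolute constant $\eps_0>0$ such that the following holds for every potential $V$ satisfying (V1)--(V3). For each $\delta>0$ there is $\beta_0$ such that, for every $\beta\ge\beta_0$, there exists $\lambda_c$ with $|\lambda_c+3|\le\delta$ at which the one-sided derivatives of the pressure \eqref{pressure} satisfy
$$
  \partial_\lambda^-p(\beta,\lambda_c)\le\delta,\qquad \Bigl|\partial_\lambda^+p(\beta,\lambda_c)-\frac2{\sqrt3}\Bigr|\le\delta .
$$
In particular, at every sufficiently low temperature the pressure fails to be differentiable.
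\end{theorem}
\noindent{\bf Proof} We may assume $\delta\le\tau^2$, and choose the parameters as in Section \ref{S:par}. We claim that for all large $L$
\begin{equation}\label{eta}
  \eta\le1/L .
\end{equation}
Suppose that $\eta>1/L$, and let $k=\lceil2\log(1/\eta)\rceil$. Then $k\le2\log L+1\le M/4$. Jensen's inequality and \eqref{contour} give, for $1\le j\le k$,
\begin{equation}\label{jensen}
  \beta\eta\,\E_{\bar t}F_j+\frac{\beta\tau n}8\,\E_{\bar t}\,\sharp\calB_j\le\log K+M^2e^{-j}.
\end{equation}

{\bf Step 1: Small contours enclose little area.} Insert $F_j\ge-CL^2$ into \eqref{jensen}. As $\tau n\ge8$ and $\beta\ge1$,
$$
  \frac{\E_{\bar t}\,\sharp\calB_j}{M^2}\le\frac{e^{-j}}\beta+\frac{\log K}{M^2}+Cn^2\eta ,
  \qquad\mbox{hence}\qquad
  \frac{\E_{\bar t}T_k}{M^2}\le\frac1\beta+\frac{k\log K}{M^2}+Cn^2k\eta .
$$
Since $\eta\le t_0$ and $\eta\log(1/\eta)\to0$ as $\eta\to0$, a small $t_0$ ensures $n^2k\eta\le\delta^2$. The other two terms are at most $\delta^2$ for large $\beta$ and $L$. So $\E_{\bar t}T_k\le C\delta^2M^2$.

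{\bf Step 2: The contradiction.} By Step 1, \eqref{J} and \eqref{F},
$$
  \E_{\bar t}F_k\ge(\delta-C\delta^2)L^2\ge\tfrac12\delta L^2 .
$$
Now use \eqref{jensen} with $j=k$, dropping its second term:
$$
  \tfrac12\beta\delta\,\eta L^2\le\log K+M^2\eta^2\le\log K+\eta L^2 .
$$
For $\beta\ge4/\delta$ this gives $\eta L^2\le\log K$. That contradicts $\eta>1/L$ when $L$ is large, and \eqref{eta} is proved.

{\bf Step 3: Infinite volume.} By \eqref{eta}, along a sequence $L\to\infty$ both $t_+$ and $t_-$ converge to one number $t_c\in[-t_0/2,t_0/2]$. On any compact interval to the left of $t_c$ we eventually have $p_L'\le\delta$. On any compact subinterval of $(t_c,t_0]$ we eventually have $\rho_*-\delta\le p_L'\le\rho_*+\delta$, by \eqref{tpm} and \eqref{J}. These bounds pass to the difference quotients of the limit $p$. The theorem follows with $\lambda_c=t_c-3$, since $t_0\le\delta$. \qed
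\\[2mm]
The same inequality describes a system with a fixed number of particles. The canonical Gibbs measure on $\T^N$ has density proportional to $e^{-\beta\calE_V}$. As a law on configurations it equals $\PP_t(\,\cdot\,|\,\sharp X=N)$, for any $t$.

\begin{theorem}\label{T:body} (Formation of a macroscopic, locally crystalline body) There is an absolute constant $C_0$ with the following property. Let $V$ satisfy (V1)--(V3), and let $0<\gamma<\frac12$. Suppose that $\beta\ge\beta_0(V,\gamma)$, $L\ge L_0(V,\gamma,\beta)$ and
$$
  \gamma\le N/L^2\le\rho_*-\gamma .
$$
Then with canonical probability at least $1-e^{-L}$ there is a polygonal set $G\subset\T$ such that
\begin{itemize}
\item[(i)] the perimeter of $G$ is at most $C_0L$,
\item[(ii)] $\bigl|\rho_*|G|-N\bigr|\le\gamma N$,
\item[(iii)] all but $\gamma N$ particles $x$ lie in $G$ and are such that $X$ is $\gamma$-crystalline in $B(x,1/\gamma)$.
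\end{itemize}
\end{theorem}
\noindent{\bf Proof} We use the parameters of Section \ref{S:par} with $\delta=\tau^2\gamma$, and write $\PP=\PP_{\bar t}$.

{\bf Step 1: The price of fixing $N$.} We show that
\begin{equation}\label{price}
  \PP(\sharp X=N)\ge e^{-C\beta L}.
\end{equation}
By Lemma \ref{L:apriori} and Markov's inequality, the events $\{\sharp X\ge N+\gamma L^2/2\}$ and $\{\sharp X<N\}$ have probability at least $\frac12$ under $\PP_{t_+}$ and $\PP_{t_-}$ respectively. By \eqref{eta} we have $\eta\,\sharp X\le CL$, so both have probability at least $e^{-C\beta L}$ under $\PP$.

Let $X$ belong to the first event and $X'$ to the second. For integers $0\le j\le L-4$, let $U_j$ and $W_j$ be the vertical strips over $[0,j)$ and $[j+2,L-2)$, and put
$$
  Y_j=(X\cap U_j)\cup(X'\cap W_j),\qquad Y_j'=(X'\cap U_j)\cup(X\cap W_j).
$$
The number $\sharp Y_j$ is below $N$ for $j=0$, is above $N$ for the last $j$, and changes by at most $CL$ in each step. So $N\le\sharp Y_j\le N+CL$ for some $j$.

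Since $V\ge-1$, removing a particle raises $H-\bar t\,\sharp X$ by at most $C$. The two strips do not interact. Hence the product of the Gibbs weights of $X$ and $X'$ is at most $e^{C\beta L}$ times that of $Y_j$ and $Y_j'$. The exchange preserves the reference measure, and integrating out the discarded particles gives a factor at most $e^{8L}$. Summing over $j$, we obtain
$$
  \PP(N\le\sharp X\le N+CL)\ge e^{-C\beta L}.
$$
Removing a particle also shows that, for $i\ge N$ and $\beta\ge\log(1/\gamma)$,
$$
  \PP(\sharp X=i+1)\le\frac{L^2}{i+1}\,e^{C\beta}\,\PP(\sharp X=i)\le e^{(C+1)\beta}\,\PP(\sharp X=i).
$$
Iterating this at most $CL$ times proves \eqref{price}.

{\bf Step 2: Contours at fixed $N$.} Let $k=\lceil2\log M\rceil$. By \eqref{eta} and \eqref{F} we have $\eta F_j\ge-CL$. So \eqref{contour} and Markov's inequality show that, for any $C_2>0$, the bounds
\begin{equation}\label{Bj}
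  \frac{\tau n}8\,\sharp\calB_j\le\frac{M^2e^{-j}}\beta+C_2L\qquad(1\le j\le k)
\end{equation}
hold outside an event of $\PP$-probability at most $kKe^{-(C_2-C)\beta L}$. Take for $C_2$ a large absolute constant. By \eqref{price} and \eqref{J}, both \eqref{Bj} and $J\le\delta^2M^2$ hold with canonical probability at least $1-e^{-L}$, once $L$ is large.

{\bf Step 3: The body.} On this event, let $G$ be the union of the blocks with $\sigma_k=+1$. Its boundary consists of sides of blocks of $\calB_k$. By \eqref{Bj} its length is at most
$$
  4n\,\sharp\calB_k\le\frac{32}\tau\,(1+C_2L),
$$
which proves (i) because $\tau$ is absolute. Summing \eqref{Bj} gives $T_k\le M^2/\beta+kC_2L\le\delta^2M^2$ for large $\beta$ and $L$. By \eqref{irregular}, the blocks which are not $k$-regular have total area at most $C\delta^2L^2$ and contain at most $C\delta^2L^2$ particles. The $k$-regular blocks outside $G$ are empty, and those inside $G$ are perfect of sign $+1$. Since $C\delta^2L^2\le\gamma^2L^2\le\gamma N$, $s\le\gamma$ and $n\ge1/\gamma$, assertions (ii) and (iii) follow. \qed

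\section{Concluding remarks}\label{S:concl}
The argument needs no information on the correlations of the dense phase. It would apply equally if that phase were a single crystal, a hexatic, or a polycrystal with very large grains. For the same reason it does not decide between these possibilities.

The softness assumption (V3) enters only in Lemma \ref{L:fill}, where it makes grain boundaries much cheaper than free surfaces. We have not tried to compute $\eps_0$. For narrow wells such grain boundaries are not to be expected \cite{FKS}, and a proof along the present lines would need control of the orientation on all scales. That case remains open here, as do the Lennard-Jones potential and the limiting shape of the body in Theorem \ref{T:body}.

\end{document}
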